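\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\defn}[1]{\textsl{#1}}
\newcommand{\cP}{\mathcal{P}}

\title{Optimal biclique decompositions from neighborhood complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The size of a partition of the edges of a graph into bicliques is the total number of vertices in these bicliques. We show that $n$-vertex graphs of neighborhood complexity $O(m^d)$ have such partitions of size $O(n\log n)$ if $d=1$, and of size $O(n^{2-1/d})$ if $d>1$, and that they can be found in quadratic time. Both size bounds and the running time improve on a theorem of Cardinal, McCarty, and Yuditsky by a logarithmic factor, and the size bounds are tight for every real $d\geq 1$. The construction for $d=1$ also gives adjacency labels of $O(\log n)$ bits for every class of linear neighborhood complexity. Together with a recent theorem of Sylvester, Zamaraev, and Zhukovskii, this proves the Small Implicit Graph Conjecture.
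\end{abstract}

\section{Introduction}

We study how compactly a graph can be described by its complete bipartite subgraphs, or \defn{bicliques}. A family of bicliques of a graph $G$ is a \defn{biclique cover} if their edge sets have union $E(G)$, and a \defn{biclique decomposition} if their edge sets partition $E(G)$. In both cases, the \defn{size} of the family $\mathcal{B}$ is $\sum_{B\in\mathcal{B}}|V(B)|$.

The graphs of interest here are those in which neighborhoods leave few traces on any set of vertices. Writing $N(v)$ for the open neighborhood of $v$, the \defn{neighborhood complexity} of an $n$-vertex graph $G=(V,E)$ is
\[
\eta_G(m)=\max_{C\subseteq V,\ |C|=m}\bigl|\{N(v)\cap C: v\in V\}\bigr|\qquad (1\leq m\leq n).
\]
Cardinal, McCarty, and Yuditsky~\cite{CMY26} proved that if $\eta_G(m)=O(m^d)$, then $G$ has a biclique decomposition of size $O(n\log^2 n)$ for $d=1$ and $O(n^{2-1/d}\log n)$ for $d>1$. They find it in randomized time $O(n^2\log n)$. We remove a logarithmic factor from each of these three bounds.

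\begin{theorem}\label{thm:main}
Fix real numbers $c,d\geq 1$. Every $n$-vertex graph $G$ with $\eta_G(m)\leq cm^d$ has a biclique decomposition:
\begin{itemize}
\item of size $O(n\log n)$, with every vertex in $O(\log n)$ bicliques, if $d=1$;
\item of size $O(n^{2-1/d})$, with every vertex in $O(n^{1-1/d})$ bicliques, if $d>1$.
\end{itemize}
A decomposition of the stated size can be computed in deterministic time $O(n^2)$ if $d=1$, and in expected time $O(n^2)$ if $d>1$.
\end{theorem}

For every real $d\geq 1$ these sizes are optimal up to a constant factor, even for covers; see Theorem~\ref{thm:LB}. The lower bound $\Omega(n^{2-1/d})$ was proved in~\cite{CMY26} for integer $d$.

The case $d>1$ needs only a small change to the argument of~\cite{CMY26}, and our main contribution is the case $d=1$. There, the earlier proof writes each neighborhood as a union of $O(\log n)$ intervals of a vertex ordering and spends $O(\log n)$ bicliques on each interval. The number of intervals cannot be reduced, even for cographs~\cite{CG14}. We instead construct $O(\log n)$ nested partitions of $V$ such that every neighborhood splits only a constant number of classes in each of them (Lemma~\ref{lem:hierarchy}). We then cut the rows and the columns of the adjacency matrix alternately along these partitions. The cuts follow weighted search trees, chosen so that the costs paid by any one vertex telescope (Theorem~\ref{thm:load}).

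\paragraph{Applications.}
Theorem~\ref{thm:main} and its proof have the following consequences.
\begin{itemize}
\item (Section~\ref{sec:labels}) Every class of linear neighborhood complexity has an adjacency labeling scheme with labels of $O(\log n)$ bits. The previous bound was $O(\log^2 n)$, due to Bonnet, Duron, Sylvester, and Zamaraev~\cite{BDSZ25}.
\item (Section~\ref{sec:zarankiewicz}) For $d>1$, a $K_{t,t}$-free graph with $\eta_G(m)=O(m^d)$ has $O(t\,n^{2-1/d})$ edges. This combines the dependence on $n$ of Fox, Pach, Sheffer, Suk, and Zahl~\cite{FPSSZ17} with the dependence on $t$ of~\cite{CMY26}.
\item (Section~\ref{sec:quantum}) The bounds of~\cite{CMY26} on stabilizer circuits for graphs of polynomial neighborhood complexity improve by a factor of $\log n$.
\end{itemize}
We do not revisit shortest paths or matrix multiplication. For linear neighborhood complexity, Bonnet, Duron, Pilipczuk, Soko{\l}owski, and Toru\'nczyk~\cite{BDPST26} have solved both problems in optimal time using a different representation.

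\paragraph{Classes of linear neighborhood complexity.}
The case $d=1$ includes the classes of bounded twin-width~\cite{BFLP24} and those of bounded merge-width or flip-width~\cite{BG25}. A hereditary class is \defn{small} if it has at most $n!\,2^{O(n)}$ labeled graphs on $n$ vertices. Sylvester, Zamaraev, and Zhukovskii~\cite[Theorem~1]{SZZ26} recently proved that every small class has linear neighborhood complexity. They deduced that small classes have biclique decompositions of size $O(n\log^2 n)$ and labels of $O(\log^2 n)$ bits. Theorems~\ref{thm:main} and~\ref{thm:labels} improve both bounds.

\begin{corollary}\label{cor:classes}
Let $\mathcal{C}$ be a hereditary small class, or a class of bounded twin-width, merge-width, or flip-width. Then the $n$-vertex graphs of $\mathcal{C}$ have biclique decompositions of size $O(n\log n)$, and $\mathcal{C}$ has an adjacency labeling scheme with labels of $O(\log n)$ bits.
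\end{corollary}

\noindent The statement about labels for small classes is the \defn{Small Implicit Graph Conjecture} of Bonnet, Duron, Sylvester, Zamaraev, and Zhukovskii~\cite{BDSZZ24}.

\paragraph{Historical remarks.}
Arbitrary graphs have biclique decompositions of size $O(n^2/\log n)$~\cite{CES83}, and one can require each vertex to lie in $O(n/\log n)$ bicliques~\cite{EP97}. For neighborhood complexity $O(m^d)$, Krapivin, Przybocki, Sanhueza-Matamala, and Subercaseaux~\cite{KPSS25} obtained size $O(n^{2-1/(d+1)})$. The correct exponent was then found in~\cite{CMY26} by means of the orderings of Welzl~\cite{W88}.

Kannan, Naor, and Rudich~\cite{KNR92} asked whether every hereditary class with $2^{O(n\log n)}$ graphs on $n$ vertices has labels of $O(\log n)$ bits. Hatami and Hatami~\cite{HH22} showed that the answer is no. Such labels were known for classes of bounded twin-width~\cite{BGKTW22}, for monotone small classes~\cite{BDSZZ24}, and for small classes excluding a biclique as a subgraph~\cite{BDSZ25}. The result closest to ours is due to Drabik, Dumas, Geniet, Nowakowski, Pilipczuk, and Toru\'nczyk~\cite[Theorem~1.5]{DDGNPT26}. They obtain such labels for classes of bounded radius-$1$ \emph{short} merge-width, and conjecture that these include all classes of bounded merge-width.

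\section{Optimal decompositions from small neighborhood complexity}\label{sec:main}

We begin with the linear case. We first bound the size of a decomposition in terms of a recursive partition of the adjacency matrix, which we call a box tree. We then construct the nested partitions and turn them into a good box tree. The case $d>1$ and the algorithms come last.

Throughout, $G=(V,E)$ is a simple graph with $n\geq 2$ vertices, and logarithms are in base~$2$. A set $F$ \defn{splits} a set $Y$ if both $Y\cap F$ and $Y\setminus F$ are nonempty.

\subsection{Biclique decompositions from box trees}

Let $\prec$ be a total order on $V$. We write $N^+(v)$ and $N^-(v)$ for the sets of neighbors of $v$ that come after and before $v$, respectively. A \defn{box} is a pair $(I,J)$ of nonempty intervals of $\prec$. Its two sets of \defn{active} vertices are
\[
A^+(I,J)=\{x\in I: N^+(x)\text{ splits }J\},\qquad
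A^-(I,J)=\{y\in J: N^-(y)\text{ splits }I\}.
\]
For a vertex of $A^+(I,J)$, we call $I$ its \defn{own} interval and $J$ the \defn{opposite} interval. For a vertex of $A^-(I,J)$ the names are exchanged. A box is \defn{alive} if both active sets are nonempty, and \defn{dead} otherwise.

A \defn{box tree} is a rooted tree of boxes with root $(V,V)$, in which dead boxes are leaves and every alive box has two children. These are obtained by cutting one of its intervals into two nonempty intervals, called the \defn{halves}, and keeping the other interval. The halves need not have equal sizes. Note that the active sets of a child are contained in the corresponding active sets of its parent.

For a sign $\sigma\in\{+,-\}$, let $U^\sigma(v)$ be the set of alive boxes $(I,J)$ of the tree with $v\in A^\sigma(I,J)$. The \defn{load} of the tree is
\[
\max_{v\in V}\ \bigl(|U^+(v)|+|U^-(v)|\bigr).
\]

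\begin{lemma}\label{lem:box}
If $G$ has a box tree of load $\lambda$, then $G$ has a biclique decomposition in which every vertex lies in at most $2\lambda$ bicliques.
\end{lemma}
\begin{proof}
Say that an edge $xy$ with $x\prec y$ is \defn{pending} at $(I,J)$ if $x\in A^+(I,J)$ and $y\in A^-(I,J)$. Each of $N^+(x)$ and $N^-(y)$ contains exactly one of $x$ and $y$, so every edge is pending at the root. No edge is pending at a leaf.

Consider an alive box $(I,J)$ at which $J$ is cut into $J_1$ and $J_2$. The case where $I$ is cut is symmetric. For $s=1,2$, we output the biclique with sides
\[
\{x\in A^+(I,J): J_s\subseteq N^+(x)\}\qquad\text{and}\qquad A^-(I,J_s)=A^-(I,J)\cap J_s,
\]
unless a side is empty. Its edges are pending at $(I,J)$, and so are the edges pending at $(I,J_s)$. Conversely, let $xy$ be pending at $(I,J)$, with $x\prec y$ and $y\in J_s$. Then $N^+(x)$ meets $J_s$, so it either contains or splits $J_s$. In the first case $xy$ lies in the biclique, and in the second it is pending at $(I,J_s)$.

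The edges pending at $(I,J)$ are thus partitioned between the two bicliques and the two children. By induction, the bicliques we output partition $E$. Each alive box yields at most two bicliques, and they use only its active vertices.
\end{proof}

\subsection{Nested partitions for graphs of linear neighborhood complexity}

In this subsection and the next, we assume that $\eta_G(m)\leq cm$. We may take $c$ to be an integer with $1\leq c\leq n$. Set
\[
\rho=4c\qquad\text{and}\qquad L=\lceil\log_\rho n\rceil .
\]
For $S\subseteq V$, let $\Pi(S)$ be the partition of $V$ in which $u$ and $v$ share a class when $N(u)\cap S=N(v)\cap S$. Thus $|\Pi(S)|\leq\max\{1,c|S|\}$. Adding a vertex $v$ to $S$ breaks in two exactly those classes that $N(v)$ splits. In particular, if $v\in S$, then $N(v)$ splits no class of $\Pi(S)$.

\begin{lemma}\label{lem:hierarchy}
There are sets $\emptyset=S_0\subseteq S_1\subseteq\dots\subseteq S_L=V$, and sets $R_0,\dots,R_L$ where $R_i$ consists of one \defn{representative} from each class of $\cP_i=\Pi(S_i)$, such that the following hold for all $0\leq i<L$ and $v\in V$.
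\begin{enumerate}[label=\textup{(\alph*)}]
\item The set $N(v)$ splits at most $\rho$ classes of $\cP_i$.
\item For every $Y\in\cP_i$, at least one of $(R_{i+1}\cap Y)\cap N(v)$ and $(R_{i+1}\cap Y)\setminus N(v)$ has at most $\rho^2$ elements.
\item $R_i\subseteq S_{i+1}$.
\end{enumerate}
Moreover, $|S_i|<\rho^i$ for all $i<L$.
\end{lemma}
\begin{proof}
Start with $S_0=\dots=S_{L-1}=\emptyset$, $S_L=V$, and arbitrary representatives. To \defn{insert $v$ at level $i$} is to add $v$ to every $S_j$ with $j\geq i$. When this breaks a class in two, one part keeps the old representative and the other receives a new one. Hence the sets $R_j$ only grow.

We repair violations one at a time, in any order. If (a) or (b) fails for $i$ and $v$, we insert $v$ at level $i$. Here $v\notin S_i$, since $N(v)$ splits a class of $\cP_i$. If (c) fails for $i$, we insert a vertex of $R_i\setminus S_{i+1}$ at level $i+1$. Each insertion enlarges some $S_j$, so the process ends, and then (a)--(c) hold. It remains to show that $|S_i|<\rho^i$ for all $i<L$ at all times. This also gives $S_0=\emptyset$.

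Suppose not, and stop just after the first insertion that violates this bound. Sizes grow by at most one in each step, and $n\leq\rho^L$. Hence $|S_i|=\rho^i$ for some $i<L$, while
\[
|S_j|\leq\rho^j\qquad\text{and}\qquad |R_j|=|\cP_j|\leq c\rho^j\qquad\text{for all }0\leq j\leq L.
\]
We count the insertions made so far at level $i$, according to the condition that caused them.

An insertion caused by (a) increases $|\cP_i|$ by more than $\rho$. There have been fewer than $c\rho^i/\rho=\rho^i/4$ of these.

For (b), observe that the sets that have been classes of $\cP_i$ at some time form a rooted binary tree under inclusion. Call such a set \defn{heavy} if it contains more than $\rho^2$ vertices of the current $R_{i+1}$. The heavy sets form a subtree closed under taking ancestors. Its leaves are pairwise disjoint, so it has at most $|R_{i+1}|/\rho^2$ leaves, and at most that many nodes with two children. Since $R_{i+1}$ only grows, every insertion at level $i$ caused by (b) broke some class into two heavy sets. A class is broken only once, so there have been at most $c\rho^{i+1}/\rho^2=\rho^i/4$ such insertions.

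An insertion at level $i$ caused by (c) adds a vertex of $R_{i-1}$ to $S_i$. There have been at most $c\rho^{i-1}=\rho^i/4$ of these, and none if $i=0$.

Any other vertex of $S_i$ was inserted at a level below $i$. This requires $i\geq1$ and places the vertex in $S_{i-1}$, so there are at most $\rho^{i-1}\leq\rho^i/4$ such vertices. Adding the four counts gives $|S_i|<\rho^i$, a contradiction.
\end{proof}

\paragraph{Remarks.}
Enlarging a set until no vertex interacts with it too much is in the spirit of the closure lemma of Drange et al.~\cite{D16} for sparse graphs. The closest construction we know is that of Dreier, M\"ahlmann, Pilipczuk, and Toru\'nczyk~\cite{DMPT26}, who also use a chain of $O(\log n)$ partitions by neighborhood traces. They build it one level at a time, and their bound accumulates a factor equal to the number of levels. A factor $\log n$ also appears in the bound of~\cite{DMMPT26} on radius-$1$ merge-width under linear neighborhood complexity. We avoid this loss by repairing all levels simultaneously.

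\subsection{Box trees of logarithmic load}

Fix the partitions and representatives of Lemma~\ref{lem:hierarchy}, and choose $\prec$ so that every class of every $\cP_i$ is an interval. Let $T$ be the rooted tree whose nodes on level $i$, for $0\leq i\leq L$, are the classes of $\cP_i$, with the parent relation given by inclusion. A set that is a class on several levels gives a separate node on each. Siblings are ordered by $\prec$.

We write $\cP_i(v)$ for the class of $\cP_i$ containing $v$. It is convenient to put $S_{L+1}=V$ and $\cP_{L+1}=\cP_L$, so that (c) also holds for $i=L$. For $0\leq i\leq L$, define
\begin{equation}\label{eq:h}
h_i(v)=\log\frac{|\cP_i(v)|}{|\cP_{i+1}(v)|}\geq0,\qquad\text{so that}\qquad\sum_{i=0}^{L}h_i(v)\leq\log n .
\end{equation}

The following notions depend on a sign $\sigma\in\{+,-\}$. A node $Z$ of $T$ is a \defn{breakpoint} of $v$ if it has a next sibling $Z'$, and $N^\sigma(v)$ contains exactly one of the representatives of $Z$ and $Z'$. We say that $v$ \defn{marks} $Z$ if $Z$ is a breakpoint of $v$ or is split by $N^\sigma(v)$. Let
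\[
w=(\rho+1)(2\rho^2+2)=O(c^3).
\]

\begin{lemma}\label{lem:marks}
The following hold for each sign $\sigma$ and each vertex $v$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $N^\sigma(v)$ splits at most $\rho+1$ nodes on each level, and none on level $L$.
\item If $v$ marks a node other than the root, then it marks its parent. It marks at most $w$ nodes on each level.
\item If $N^\sigma(v)$ splits a union of consecutive siblings, then $v$ marks one of them.
\item If $v$ marks a node $Z$ on level $j$ but no child of $Z$, then every vertex of $\cP_{j+1}(v)$ marks $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If an interval $Y$ does not contain $v$, then $N^\sigma(v)\cap Y$ is either empty or equal to $N(v)\cap Y$. So the bound $\rho+1$ follows from (a). On level $L$, the set $N(v)$ splits no class, because $v\in S_L$. In particular it is disjoint from $\cP_L(v)$, as $v\notin N(v)$. Hence $N^\sigma(v)$ splits no class on that level either.

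(ii) The parent of a marked node is split by $N^\sigma(v)$, and so is marked. Now read the representatives of the children of a node from left to right. By (b), the indicator of $N(v)$ changes value at most $2\rho^2$ times along this sequence. The indicator of $N^\sigma(v)$ is obtained by setting a prefix or a suffix to zero, so it changes value at most $2\rho^2+1$ times. By (i), each level therefore has at most $(\rho+1)(2\rho^2+1)$ breakpoints of $v$, and at most $\rho+1$ other marked nodes.

(iii) Suppose that none of these siblings is split. Then each is contained in $N^\sigma(v)$ or disjoint from it, and both kinds occur. Some two consecutive siblings are of different kinds, and the first of the two is a breakpoint.

(iv) If $Z$ were split by $N^\sigma(v)$, then $j<L$ by (i), and $v$ would mark a child of $Z$ by (iii). So $Z$ is a breakpoint of $v$, a property that depends only on $N^\sigma(v)\cap R_j$. Let $u\in\cP_{j+1}(v)$. Since $R_j\subseteq S_{j+1}$, we have $N(u)\cap R_j=N(v)\cap R_j$, and each vertex $r$ of this set is adjacent to all of $\cP_{j+1}(v)$. As $G$ has no loops, $r$ lies outside the interval $\cP_{j+1}(v)$, and so it is on the same side of $u$ as of $v$. Thus $N^\sigma(u)\cap R_j=N^\sigma(v)\cap R_j$, and $Z$ is a breakpoint of $u$.
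\end{proof}

A node of $T$ may have many children. We separate them by binary cuts using the classical weighted search trees of Gilbert and Moore, whose construction we recall.

\begin{lemma}[\cite{GM59}]\label{lem:GM}
Given positive weights $\omega_1,\dots,\omega_t$ of sum at most $2$, there is a full binary tree with leaves $1,\dots,t$, from left to right, in which leaf $j$ has depth at most $\log(1/\omega_j)+3$.
\end{lemma}
\begin{proof}
Place item $j$ at the point $\omega_1+\dots+\omega_{j-1}+\omega_j/2$ of $[0,2)$. Bisect $[0,2)$ recursively until each piece holds at most one item. All other items are at distance more than $\omega_j/2$ from item $j$, so it is alone after at most $\lceil\log(1/\omega_j)\rceil+2$ bisections. Delete the empty pieces and suppress the nodes with one child.
\end{proof}

Let $\mu^\sigma(X,Z)$ be the number of vertices of $X$ that mark $Z$ for the sign $\sigma$. Suppose that $X,Y\in\cP_i$, where $i<L$, and that $\mu^\sigma(X,Y)>0$. We give each child $Z$ of $Y$ the weight
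\begin{equation}\label{eq:weight}
\frac{|Z|}{|Y|}+\frac{\mu^\sigma(X,Z)}{w\,\mu^\sigma(X,Y)}.
\end{equation}
By Lemma~\ref{lem:marks}(ii), these weights sum to at most $2$. Let $D^\sigma(X,Y)$ be the tree given by Lemma~\ref{lem:GM}. Its leaves are the children of $Y$, and we identify each of its nodes with the interval formed by the leaves below it. The first term of~\eqref{eq:weight} makes this tree cheap for the vertices of $Y$, and the second makes it cheap for those of $X$.

\begin{theorem}\label{thm:load}
Every $n$-vertex graph with $\eta_G(m)\leq cm$ has a vertex ordering and a box tree of load $O(c^3\log n)$.
\end{theorem}
\begin{proof}
We grow the tree from $(V,V)$ in rounds $i=0,1,\dots$, never cutting a dead box. At the start of round $i$, every alive leaf is a box $(X,Y)$ with $X,Y\in\cP_i$. Since it is alive, we have $i<L$ by Lemma~\ref{lem:marks}(i), and both $D^+(X,Y)$ and $D^-(Y,X)$ are defined. We process it in two steps.
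\begin{enumerate}
\item Cut the second interval repeatedly, following $D^+(X,Y)$, until it is a child $Y'$ of $Y$.
\item In each resulting alive box $(X,Y')$, cut the first interval repeatedly, following $D^-(Y,X)$, until it is a child of $X$.
\end{enumerate}
After at most $L$ rounds all leaves are dead, so we have a box tree.

Fix a vertex $v$ and a sign $\sigma$, and abbreviate $h_i=h_i(v)$. We count the boxes of $U^\sigma(v)$ according to which interval is cut.

\smallskip\noindent\emph{The own interval is cut.}
Consider such a box, cut in round $i$. The opposite interval is a node of $T$ split by $N^\sigma(v)$. It lies on level $i+1$ if $\sigma=+$, and on level $i$ if $\sigma=-$. There are at most $\rho+1$ choices for this node, and each choice determines the search tree being followed. The own interval is a proper ancestor of the leaf $\cP_{i+1}(v)$ in that search tree. By the first term of~\eqref{eq:weight}, this leaf has depth at most $h_i+3$. By~\eqref{eq:h}, the number of these boxes over all rounds is at most
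\begin{equation}\label{eq:own}
(\rho+1)(\log n+3L).
\end{equation}

\smallskip\noindent\emph{The opposite interval is cut.}
Consider such a box, cut in round $i$. The own interval is determined: it is $\cP_i(v)$ if $\sigma=+$, and $\cP_{i+1}(v)$ if $\sigma=-$. The opposite interval is an internal node of $D^\sigma(\cP_i(v),Y)$ for some $Y\in\cP_i$, and it is split by $N^\sigma(v)$. By Lemma~\ref{lem:marks}(iii), it is a proper ancestor, in this search tree, of a child $Z$ of $Y$ that $v$ marks. It therefore suffices to add up the depths of the marked nodes in their search trees.

We may assume that $v$ marks some node. By Lemma~\ref{lem:marks}(ii), the marked nodes form a subtree $T_v$ of $T$ that contains the root and has at most $w$ nodes on each level. For a node $Z$ of $T_v$ on level $j$, put
\[
a(Z)=\mu^\sigma(\cP_j(v),Z),\qquad\text{so that}\qquad 1\leq a(Z)\leq|\cP_j(v)|.
\]
Let $YZ$ be an edge of $T_v$, where the parent $Y$ is on level $i$. Since $\cP_{i+1}(v)\subseteq\cP_i(v)$, we have $\mu^\sigma(\cP_i(v),Z)\geq a(Z)$. By the second term of~\eqref{eq:weight}, the depth of $Z$ in $D^\sigma(\cP_i(v),Y)$ is at most $\log(a(Y)/a(Z))+\log w+3$. The number of boxes in this case is thus at most
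\begin{equation}\label{eq:opp}
wL(\log w+3)+\sum_{YZ\in E(T_v)}\log\frac{a(Y)}{a(Z)}.
\end{equation}

To bound the sum, partition the edges of $T_v$ into downward paths that each end at a leaf of $T_v$. This can be done by continuing the edge that enters each internal node with any one of the edges that leave it. Take one of these paths, running from level $p$ to a leaf $Z$ on level $q>p$. By Lemma~\ref{lem:marks}(iv), we have $a(Z)\geq|\cP_{q+1}(v)|$. The terms along the path telescope, so they contribute at most
\[
\log\frac{|\cP_p(v)|}{|\cP_{q+1}(v)|}=h_p+h_{p+1}+\dots+h_q .
\]
If $h_i$ occurs in this expression, then the path contains an edge whose lower end is on level $i$ or $i+1$. The tree $T_v$ has at most $2w$ such edges, and the paths are edge-disjoint. So each $h_i$ is counted at most $2w$ times, and by~\eqref{eq:h} the sum in~\eqref{eq:opp} is at most $2w\log n$.

\smallskip
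Finally, $\log w=O(\log\rho)$ and $\rho\leq4n$, so $L\log w=O(\log n)$. Adding~\eqref{eq:own} and~\eqref{eq:opp} gives $|U^\sigma(v)|=O(w\log n)=O(c^3\log n)$.
\end{proof}

Lemma~\ref{lem:box} and Theorem~\ref{thm:load} prove the first item of Theorem~\ref{thm:main}.

\subsection{Graphs of polynomial neighborhood complexity}

For $d>1$ we start from Welzl orders, as in~\cite{CMY26}. Given an order on $V$, let $\ell(v)$ be the number of maximal intervals contained in $N(v)$. The next theorem is due to Welzl~\cite{W88} up to a logarithmic factor. The sharp form uses the packing lemma of Haussler~\cite{H95}; see~\cite{MWW93} and~\cite[Chapter~5]{M99}.

\begin{theorem}[\cite{W88,MWW93}]\label{thm:welzl}
Fix $c\geq1$ and $d>1$. If $\eta_G(m)\leq cm^d$, then $V$ has an order in which $\ell(v)=O(n^{1-1/d})$ for every vertex $v$.
\end{theorem}

We replace the binary tree used in~\cite{CMY26} with a tree of constant height.

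\begin{lemma}\label{lem:wide}
Let $k\geq1$ be an integer and let $b=\lceil n^{1/k}\rceil$. For any order on $V$, there is a biclique decomposition of $G$ in which each vertex $v$ lies in at most $2k\,\ell(v)+kb^2$ bicliques.
\end{lemma}
\begin{proof}
Build a rooted tree whose leaves are the vertices in order, all at depth $k$, and in which each node has at most $b$ children. Identify each node with the interval of leaves below it. An interval is \defn{canonical} if it is a union of consecutive children of one node. Each vertex lies in at most $kb^2$ canonical intervals.

Every interval $I$ is a disjoint union of at most $2k$ canonical intervals. Indeed, take the non-root nodes contained in $I$ that have no proper non-root ancestor contained in $I$, and group them by parent. Each group forms a canonical interval. Each of these parents contains an endpoint of $I$, so there are at most two of them at each depth.

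For each $v$, use this to partition $N^-(v)$ into at most $2k\,\ell(v)$ canonical intervals. For each canonical interval $J$ that is used, output the biclique between $J$ and the vertices that use it. Every edge is covered exactly once, through the partition chosen for its later endpoint. A vertex $v$ is on the side $J$ of at most $kb^2$ bicliques, and on the other side of at most $2k\,\ell(v)$.
\end{proof}

With $k=\lceil2d/(d-1)\rceil$ we have $b^2\leq4n^{2/k}\leq4n^{1-1/d}$. Hence Theorem~\ref{thm:welzl} and Lemma~\ref{lem:wide} prove the second item of Theorem~\ref{thm:main}.

\paragraph{Remarks.}
Storing more canonical intervals so that each query needs only a constant number of them is a standard trade-off in range searching; see Bentley and Maurer~\cite{BM80}.

\subsection{Algorithms}

We now treat $c$ and $d$ as known constants. The graph is given by its adjacency matrix $M$, and we work on a word RAM with words of $\Theta(\log n)$ bits. For $d=1$, we use the following data structure.

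\begin{theorem}[\cite{BDPST26}]\label{thm:matvec}
Fix $c$. If $\eta_G(m)\leq cm$, then after deterministic preprocessing in time $O(n^2)$, the product of $M$ with any vector can be computed in time $O(n)$.
\end{theorem}

\begin{theorem}\label{thm:alglinear}
For fixed $c$, the box tree of Theorem~\ref{thm:load} and its biclique decomposition can be computed in deterministic time $O(n^2)$.
\end{theorem}
\begin{proof}
Consider the process of Lemma~\ref{lem:hierarchy}. Since $\rho^{L-1}<n$, both $\sum_i|S_i|$ and $\sum_i|\cP_i|$ are $O(n)$. So a vertex is added to some $S_i$ only $O(n)$ times in total, and only $O(n)$ classes and representatives are ever created. Refining one partition by one vertex takes time $O(n)$, and $\cP_L$ is found by $n$ such refinements.

For each current class $Y\in\cP_i$ with $i<L$, we store the products of $M$ with the indicator vectors of $Y$ and of $Y\cap R_{i+1}$. We compute them when $Y$ is created and whenever it gains a vertex of $R_{i+1}$. This amounts to $O(n)$ applications of Theorem~\ref{thm:matvec}. After each such change we spend time $O(n)$ to update three items: the number of classes of $\cP_i$ split by each neighborhood, a vertex violating (a) on level $i$, and a vertex violating (b) for $Y$, if such vertices exist. The next violation of (a), (b), or (c) can then be found in time $O(n)$. The whole process takes time $O(n^2)$.

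After ordering the vertices, we compute prefix sums along the rows of $M$. These tell us in constant time whether $N^\sigma(v)$ contains, misses, or splits an interval. Since $T$ has $O(n)$ nodes, all marks are found in time $O(n^2)$. Prefix sums of the marks give each $\mu^\sigma(X,Z)$ in constant time. There are $O(\sum_i|\cP_i||\cP_{i+1}|)=O(n^2)$ weights~\eqref{eq:weight}, and we compute them together with their partial sums. The weights of one search tree have a common denominator $O(n^2)$, so the arithmetic is exact.

We construct only those cuts of the search trees that the box tree uses. There are $O(n\log n)$ of them, since each alive box has an active vertex. All weights are at least $1/n$, so each cut is found by $O(\log n)$ bisections and one binary search. Lastly, the active sets of the children of a box and the bicliques of Lemma~\ref{lem:box} are obtained by scanning the active sets of that box. Over all alive boxes, these sets have total size $O(n\log n)$.
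\end{proof}

For $d>1$, we need an order in which $\sum_v\ell(v)$ is small. We use the following ingredient of the proof of the packing lemma; see also~\cite[Section~5.3]{M99}.

\begin{lemma}[\cite{H95}]\label{lem:haussler}
Let $\mathcal{F}$ be a finite set system of VC-dimension at most $\delta$, with nonnegative weights $f(F)$. The sum of $\min\{f(F),f(F')\}$ over the unordered pairs with $|F\triangle F'|=1$ is at most $2\delta\sum_{F\in\mathcal{F}}f(F)$.
\end{lemma}

\begin{lemma}\label{lem:order}
Fix $c\geq1$ and $d>1$. If $\eta_G(m)\leq cm^d$, then an order with $\sum_v\ell(v)=O(n^{2-1/d})$ can be computed in expected time $O(n^2)$.
\end{lemma}
\begin{proof}
A set of size $s\geq1$ shattered by neighborhoods satisfies $2^s\leq cs^d$. So the neighborhoods have VC-dimension $\delta=O(1)$. We build a spanning tree on $V$, where a pair $uv$ has cost $|N(u)\triangle N(v)|$.

Start with $Q=V$, and repeat the following while $m=|Q|\geq2c$. Let $t=\lfloor(m/(2c))^{1/d}\rfloor$ and choose a uniformly random $t$-element set $S\subseteq V$. Group the vertices of $Q$ by their neighborhoods in $S$; there are at most $ct^d\leq m/2$ groups. In each group, choose a uniformly random leader and join the other members to it. Then replace $Q$ by the set of leaders. When fewer than $2c$ vertices remain, join them by a path, at cost $O(n)$. An iteration takes time $O(mn)$, so the total time is $O(n^2)$.

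Consider one iteration. For a group $X$ and a vertex $y$, let $\alpha=|X\cap N(y)|$ and $\beta=|X\setminus N(y)|$. The expected number of new tree edges in $X$ with exactly one end in $N(y)$ is $2\alpha\beta/(\alpha+\beta)\leq2\min\{\alpha,\beta\}$. Let $g(S,y)$ be the sum of these minima over all groups, and note that $g(S,y)=0$ for $y\in S$. Given a set $S'$ of size $t+1$, apply Lemma~\ref{lem:haussler} to the sets $N(u)\cap S'$ with $u\in Q$, weighted by multiplicity. This gives
\[
\sum_{y\in S'}g(S'\setminus\{y\},y)\leq2\delta m .
\]
Choosing $S$ and then a uniform $y\notin S$ is equivalent to choosing a uniform $S'$ and then a uniform $y\in S'$. The expected cost of the iteration is therefore at most $4\delta mn/(t+1)=O(nm^{1-1/d})$. As $m$ at least halves in each iteration, the cost $W$ of the tree has expectation $O(n^{2-1/d})$. We evaluate $W$ in time $O(n^2)$ and restart if it exceeds twice this bound. By Markov's inequality, the expected number of attempts is at most two.

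Order $V$ by a preorder traversal of the tree. By the triangle inequality, the costs of consecutive pairs sum to at most $2W$. This sum also counts, over all $v$, the consecutive pairs with exactly one member in $N(v)$, and each $v$ has at least $2\ell(v)-2$ of those. Hence $\sum_v\ell(v)\leq W+n$.
\end{proof}

For this order and $k=\lceil2d/(d-1)\rceil$, the decomposition of Lemma~\ref{lem:wide} has size $O(n^{2-1/d})$. It is obtained in time $O(n^2)$ by scanning $M$ and bucketing the canonical intervals by their endpoints. Together with Theorem~\ref{thm:alglinear}, this completes the proof of Theorem~\ref{thm:main}.

\paragraph{Remarks.}
The passage from a cheap spanning tree to an order goes back to Welzl~\cite{W88} and is also used in~\cite{CMY26}. For related algorithms that group vertices by their neighborhoods in a random sample, see Dreier and Kuske~\cite{DK26} and the references there.

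\section{Applications}

We turn to adjacency labels, to the Zarankiewicz problem and the tightness of Theorem~\ref{thm:main}, and to quantum circuits.

\subsection{Adjacency labeling}\label{sec:labels}

An \defn{adjacency labeling scheme} for a class assigns distinct binary strings to the vertices of each of its graphs. A single decoder, which does not know the graph, must determine from any two labels whether the corresponding vertices are adjacent. Listing the names of the bicliques that contain a vertex would take $O(\log^2n)$ bits. A box tree does better, because the boxes in which a vertex is active form a rooted subtree and so need no names.

\begin{theorem}\label{thm:labels}
The graphs with $\eta_G(m)\leq cm$ have an adjacency labeling scheme with labels of $O(c^3\log n)$ bits.
\end{theorem}
\begin{proof}
Take the box tree of Theorem~\ref{thm:load}. Active sets only shrink going down the tree, so each $U^\sigma(v)$ is either empty or a subtree containing the root. For each box of $U^\sigma(v)$, we form a record of fixed length that states:
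\begin{itemize}
\item which of the two intervals is cut;
\item if it is the own interval, which half contains $v$;
\item if it is the opposite interval, whether $N^\sigma(v)$ contains, misses, or splits each half;
\item which of the two children belong to $U^\sigma(v)$.
\end{itemize}
For each sign, the label of $v$ has one bit saying whether $U^\sigma(v)$ is empty, followed by these records in preorder. The last field lets the decoder recover the shape of the subtree and the end of the list. We finish with the position of $v$ in $\prec$, written with $\lceil\log n\rceil$ bits. The total length is $O(c^3\log n)$.

Given two labels, the decoder compares positions to name the vertices $x\prec y$. It then uses only $U^+(x)$ and $U^-(y)$. If one of them is empty, then $x$ and $y$ are nonadjacent, since every edge is pending at the root. Otherwise the decoder descends from the root, staying in boxes $(I,J)$ that belong to both subtrees.

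Suppose that $J$ is cut; the other case is symmetric. The record of $y$ identifies the half $J_s$ containing $y$. If the record of $x$ says that $N^+(x)$ contains or misses $J_s$, then the vertices are adjacent or nonadjacent, respectively. Otherwise $x\in A^+(I,J_s)$ and $y\in A^-(I,J_s)$. Then $(I,J_s)$ is alive and belongs to both subtrees, and the decoder moves to it. The tree is finite, so the decoder stops with the correct answer.
\end{proof}

This completes the proof of Corollary~\ref{cor:classes}. By the correspondence between labels and universal graphs~\cite{KNR92}, the result for small classes can be restated as follows.

\begin{corollary}
For every hereditary small class and every $n$, there is a graph on $n^{O(1)}$ vertices that contains every $n$-vertex graph of the class as an induced subgraph.
\end{corollary}

\subsection{Zarankiewicz problem}\label{sec:zarankiewicz}

In a graph with no $K_{t,t}$ subgraph, every biclique $B$ has a side with fewer than $t$ vertices, and so has at most $t|V(B)|$ edges. As observed in~\cite{CMY26}, a biclique cover of size $s$ then gives
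\begin{equation}\label{eq:zar}
|E(G)|\leq ts .
\end{equation}
Applying Theorem~\ref{thm:main}, we obtain the following.

\begin{corollary}
For all $c\geq1$ and $d>1$, there is a constant $c'$ such that, for every $t$, each $K_{t,t}$-free graph on $n$ vertices with $\eta_G(m)\leq cm^d$ has at most $c'\,t\,n^{2-1/d}$ edges.
\end{corollary}

Inequality~\eqref{eq:zar} also yields lower bounds on covers. It was applied in~\cite{CMY26} to norm graphs, which requires $d$ to be an integer. Random graphs work for every $d>1$.

\begin{theorem}\label{thm:LB}
For every real $d\geq1$, there is a constant $c$ such that, for all large $n$, some $n$-vertex graph $G$ with $\eta_G(m)\leq cm^d$ has only biclique covers of size $\Omega(n\log n)$ if $d=1$, and of size $\Omega(n^{2-1/d})$ if $d>1$.
\end{theorem}
\begin{proof}
For $d=1$, take $G=K_n$. Its neighborhood complexity is at most $m+1\leq2m$, and every biclique cover of $K_n$ has size at least $n\log n$~\cite{H64,KS67}.

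For $d>1$, include each edge independently with probability $p=n^{-1/d}$, and let $t=\lfloor2d\rfloor+1$. The expected number of copies of $K_{t,t}$ is at most $n^{2t}p^{t^2}=o(1)$. So with probability $1-o(1)$, the graph is $K_{t,t}$-free and has $\Omega(n^{2-1/d})$ edges. By~\eqref{eq:zar}, it suffices to show that $\eta_G(m)=O(m^d)$ with probability $1-o(1)$. This is trivial for $m>n^{1/d}$, as $\eta_G(m)\leq n$.

Let $q=\lfloor d\rfloor+1$ and $K=\max\{e^2,4d/(q-d)\}$. Fix a set $C$ of size $m\leq n^{1/d}$, and let $Z_C$ count the vertices outside $C$ with at least $q$ neighbors in $C$. This is a binomial variable with mean at most $n(mp)^q=m^d(mp)^{q-d}$. Chernoff's bound gives
\[
\Pr[Z_C\geq Km^d]\leq\left(\frac{e\,(mp)^{q-d}}{K}\right)^{Km^d}.
\]
If $m\leq n^{1/(2d)}$, then $mp\leq n^{-1/(2d)}$, and the right-hand side is at most $n^{-2m^d}\leq n^{-2m}$. Otherwise, using $mp\leq1$, it is at most $e^{-m^d}$. This is again at most $n^{-2m}$, because $m^{d-1}\geq2\ln n$ for large $n$.

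There are at most $n^m$ sets of size $m$. So with probability $1-o(1)$ we have $Z_C<K|C|^d$ for all $C$ with $1\leq|C|\leq n^{1/d}$. In that event, the vertices of $C$ give at most $m$ traces on $C$, the vertices counted by $Z_C$ give at most $Km^d$, and the remaining vertices give at most $(m+1)^{q-1}\leq2^dm^d$. We may take $c=1+K+2^d$.
\end{proof}

\subsection{Quantum circuit complexity}\label{sec:quantum}

The \defn{graph state} of $G$ is obtained from the all-zero state on $n$ qubits by applying a Hadamard gate to every qubit and then a controlled-$Z$ gate along every edge. A \defn{stabilizer circuit} uses only Hadamard, phase, and controlled-$Z$ gates. It is proved in~\cite{CMY26} that if $G$ has a biclique decomposition of size $s$, then a stabilizer circuit with $O(s+n)$ gates prepares its graph state. Substituting Theorem~\ref{thm:main} gives the following bounds.

\begin{corollary}
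Fix $c,d\geq1$. The graph state of an $n$-vertex graph with $\eta_G(m)\leq cm^d$ can be prepared by a stabilizer circuit with $O(n\log n)$ gates if $d=1$, and with $O(n^{2-1/d})$ gates if $d>1$.
\end{corollary}

\end{document}
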